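\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}

\begin{document}
\title{Superrigidity for smooth actions of irreducible lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product $G$ of $k\ge2$ simple Lie groups. In a range of dimensions that grows linearly with $k$, we prove that every smooth $\Gamma$-action on a closed manifold extends to $G$, up to a commuting compact error. For factors of higher rank no invariant volume is needed. For volume-preserving actions, factors of rank one are allowed, so $\Gamma$ need not have property (T). We also prove, for all these lattices, that subexponential growth of derivatives implies an invariant Riemannian metric.
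\end{abstract}

\section{Introduction}

By Margulis' superrigidity theorem, a linear representation of a higher-rank lattice $\Gamma<G$ comes from a representation of $G$, up to a compact error. Zimmer's program asks how much of this survives when the linear group is replaced by $\Diff(M)$. Its first prediction concerns the dimensions in which $G$ has no action to offer.

\begin{conj}[Zimmer]
Let $\Gamma$ be a lattice in a semisimple Lie group $G$ whose simple factors have real rank at least $2$. An action of $\Gamma$ on a closed manifold $M$ preserves a Riemannian metric if $\dim M<v(G)$, or if it preserves a volume and $\dim M<n(G)$.
\end{conj}

Here $n(G)$ is the least dimension of a non-trivial real representation of the Lie algebra of $G$, and $v(G)$ is the least codimension of a proper parabolic subgroup. We also need $r(G)$, the least number of coarse restricted roots missing from a proper parabolic subgroup. For split groups $r(G)=v(G)$.

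Brown, Fisher and Hurtado \cite{BFH1,BFH2} proved the conjecture for $\dim M<r(G)$. Zhang \cite{Zh} reached $v(G)$ for cocompact lattices in $\SL(n,\mathbb C)$, and An, Brown and Zhang \cite{ABZ} did so for many other non-split groups. Lee and Miller \cite{LM} recently proved the volume-preserving case for smooth actions. All these proofs use property (T).

Less is known in the dimensions where $G$ does act. Ghys \cite{Gh} classified actions on the circle. For lattices in $\SL(n,\R)$, actions in dimension $n-1$ are classified in \cite{BRHW2}. Rodriguez Hertz and Wang treat real-analytic actions in dimension $n$ \cite{RW1}, and real-analytic actions with an ergodic volume \cite{RW2}. Furman and Monod \cite{FuM} obtain dimension bounds for volume-preserving actions of products under a spectral irreducibility assumption.

For a product, each of $n(G)$, $v(G)$, $r(G)$ is a \emph{minimum} over the factors. We show that for irreducible lattices the conclusion of Margulis' theorem holds in $\Diff^\infty(M)$ up to a \emph{sum} over the factors.

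Throughout, $G=G_1\times\dots\times G_k$ with $k\ge2$, where each $G_i$ is a connected non-compact simple Lie group with finite center. The lattice $\Gamma<G$ is irreducible, that is, dense in every proper subproduct. It need not be cocompact. The manifold $M$ is closed and connected, $d=\dim M$, and $\alpha:\Gamma\to\Diff^\infty(M)$ is a homomorphism.

Let $\tilde\Gamma$ be the preimage of $\Gamma$ in the universal cover $\tilde G$. We say that $\alpha$ \emph{extends to $G$} if there are a smooth action $\rho$ of $\tilde G$ on $M$, a compact group $K<\Diff^\infty(M)$ commuting with $\rho$, and a homomorphism $\kappa:\tilde\Gamma\to K$, such that
\[
\alpha(\gamma)=\rho(\tilde\gamma)\,\kappa(\tilde\gamma)
\quad\text{for every lift $\tilde\gamma$ of every $\gamma\in\Gamma$.}
\]

\begin{thm}\label{A}
Suppose that every $G_i$ has real rank at least $2$. Then $\alpha$ extends to $G$ if
\begin{enumerate}
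\item[(a)] $d<r(G_1)+\dots+r(G_k)$, or
\item[(b)] $\alpha$ preserves a volume and $d<n(G_1)+\dots+n(G_k)$.
\end{enumerate}
\end{thm}

The next two theorems allow factors of any rank, such as $\SL(2,\R)$, $\SL(2,\mathbb C)$ or $\mathrm{SO}(m,1)$.

\begin{thm}\label{B}
If $\alpha$ preserves a volume and $d\le 2k-3$, then $\alpha$ extends to $G$.
\end{thm}

\begin{thm}\label{C}
In any dimension, $\alpha$ preserves a smooth Riemannian metric if
\begin{enumerate}
\item[(a)] it has subexponential growth of derivatives, that is, $\log\sup_y\|D_y\alpha(\gamma)\|=o(|\gamma|)$, or
\item[(b)] it preserves a volume, and the induced $G$-action has zero fiberwise Lyapunov exponents for this volume.
\end{enumerate}
\end{thm}

Theorem \ref{C}(a) is the step for which \cite{BFH1} uses strong property (T).

\begin{cor}\label{D}
In the setting of Theorem \ref{A}(b) or Theorem \ref{B}, if also $d<\dim G_i$ for all $i$, then $\alpha$ preserves a smooth Riemannian metric. In particular, if $k\ge3$, every smooth area-preserving action of $\Gamma$ on a closed surface is isometric.
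\end{cor}

For example, let $\mathcal O$ be the ring of integers of a totally real field of degree $k$, and let $\Gamma=\SL(n,\mathcal O)$. Its action on the torus $\mathbb T^{nk}$ does not extend to $G$, because it has infinite image on homology. Let $n\ge3$. Then all smooth actions in dimension less than $(n-1)k$ extend, and so do all volume-preserving ones in dimension less than $nk$. Thus Theorem \ref{A}(b) is optimal. By Corollary \ref{D} and Margulis' theorem, volume-preserving actions are finite in dimension less than $\min(nk,n^2-1)$. This is also optimal, whereas the conjecture predicts only the bound $n$. For the Hilbert modular groups, $n=2$, the torus shows that $2k-3$ in Theorem \ref{B} cannot be replaced by $2k$.

\subsection{The method}
In our range of dimensions, some factor of $G$ has zero exponents for some measure on the suspension. We show that this factor is then equicontinuous on all of $M$, and that this forces the action to extend to the other factors.

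For a factor with property (T), the first step is a relative version of the argument of Lee and Miller \cite{LM}. Two ideas in Section \ref{sT} are theirs: almost invariant random local data built from a quasi-invariant measure on a diffeomorphism group, and the passage to flags over the boundary of the good set. They credit \cite{RW1} as an inspiration.

Without property (T) we need a substitute. It is a uniform spectral gap for representations in which orbits have subexponential dimension growth (Proposition \ref{gap}). It exploits the fact that spectral subspaces of one factor are invariant under another, as do \cite{Sh,KS,BGL}. A sampling argument transfers this gap to spaces of charts, where it is not available directly.

\subsection{What is not proved}
We treat only $C^\infty$ actions, and we add nothing for simple $G$. We do not claim that the bounds in Theorems \ref{A}(a) and \ref{B} are optimal. In particular, Theorem \ref{B} says nothing about surfaces when $k=2$. For factors of rank one and no invariant volume, we prove only Theorem \ref{C}(a).

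\subsection*{Notation}
We write $\gamma y$ for $\alpha(\gamma)y$, and $|\cdot|$ for word length with respect to a compact generating set. We fix a Riemannian metric on $M$. The frame bundle $FM$ consists of the linear isomorphisms $u:\R^d\to T_yM$, and $FS$ is its restriction to $S\subset M$. For a linear isomorphism $u$, put $|u|=\max(\|u\|,\|u^{-1}\|)$.

\section{Preliminaries}

\subsection{Suspension space}
Let $\Omega=\Gamma\backslash G$, with its Haar probability measure. For a $\Gamma$-space $T$, let $X_T=\Gamma\backslash(G\times T)$, where $\Gamma$ acts diagonally. The group $G$ acts on $X_T$ by right translations. Fix a fundamental domain $D\subset G$. For $g\in D$ and $z\in G$ write
\[
gz=\gamma(g,z)\,g',\qquad \gamma(g,z)\in\Gamma,\quad g'\in D .
\]
Then $z$ sends $(g,t)$ to $(g',\gamma(g,z)^{-1}t)$. By \cite{LMR} and \cite[\S2]{Sh}, we can choose $D$ so that $g\mapsto\sup_{|z|\le1}|\gamma(g,z)|$ is integrable.

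Let $A=\prod A_i$ be a maximal split torus, with Lie algebra $\fa=\bigoplus\fa_i$. Let $W_i$ be the Weyl group of $G_i$.

Fix on each $G_i$ a probability measure $m_i=m_i'*m_i'$, where $m_i'$ is symmetric, absolutely continuous and compactly supported. In a unitary representation, $m_i$ acts by a positive contraction $P_i$. We use two known facts.
\begin{enumerate}
\item[(F1)] There is $\eta_0>0$ such that $\|P_i\|\le1-\eta_0$ on $L^2_0(\Omega)$ for every $i$. This is the strong spectral gap of an irreducible lattice; see \cite{KS} and the references there.
\item[(F2)] A non-trivial irreducible unitary representation of $G_i$ has no almost invariant vectors. If a unitary representation $\sigma$ of $G_i$ has none, neither does $\sigma\otimes\bar\sigma$. See \cite{Co,Be}.
\end{enumerate}

\subsection{Families of measures}
Let $J\subset\{1,\dots,k\}$ be non-empty, and put
\[
Z=\prod_{j\in J}G_j,\qquad L=\prod_{i\notin J}G_i,\qquad P=\prod_{j\in J}P_j .
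\]
Write $g_L$ for the projection of $g$ to $L$, and $\Gamma_E=\{\gamma\in\Gamma:\gamma_L\in E\}$ for $E\subset L$.

A \emph{$Z$-family} on a $\Gamma$-space $T$ is a measurable family $(\nu_\ell)_{\ell\in L}$ of probability measures on $T$ with $\gamma\nu_\ell=\nu_{\gamma_L\ell}$ for almost every $\ell$. This is the same as a $Z$-invariant probability measure on $X_T$ that projects to Haar measure. It is also the same as a $\Gamma$-invariant measure on $L\times T$ that projects to Haar measure on $L$. Since $Z$ is ergodic on $\Omega$, it suffices that the projection to $\Omega$ be absolutely continuous.

A $Z$-family $\nu$ on $M$ has \emph{vanishing exponents} if all fiberwise Lyapunov exponents of $A\cap Z$ are zero almost everywhere. By subadditivity and the Cartan decomposition, this is equivalent to
\begin{equation}\label{van}
\int_D\int_M\log\bigl|D_y\gamma(g,z)^{-1}\bigr|\,d\nu_{g_L}(y)\,dg=o(|z|)
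\quad\text{as $z\to\infty$ in $Z$.}
\end{equation}

\begin{lemma}\label{flag}
A $Z$-family on the bundle of full flags of $TM$ projects to a $Z$-family with vanishing exponents.
\end{lemma}
\begin{proof}
Over the flag bundle the derivative cocycle is triangular. So the exponents of $a\in A_j$ are the Birkhoff averages of integrable real cocycles $c(a,\cdot)$. For $a\neq e$, the $a$-invariant functions are the $G_j$-invariant ones, by Moore's theorem. The conditional expectation of $c(z,\cdot)$ onto these functions is additive in $z\in G_j$. It is therefore zero.
\end{proof}

Suppose that $\alpha$ preserves a volume. Call $i$ \emph{active} at a point of $X_M$ if $A_i$ has a non-zero fiberwise exponent there. The set of active indices is $G$-invariant, by Moore's theorem and commutation. So it defines a partition of $M$ into $\Gamma$-invariant sets $S_I$, where $I$ is the set of active indices.

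\subsection{Square roots of measures}
We regard $\sqrt\lambda$, for a probability measure $\lambda$, as a unit vector in the Hilbert space of half-densities. Groups of measurable transformations act on this space unitarily. The inner product $\langle\sqrt\lambda,\sqrt{\lambda'}\rangle$ is jointly concave in $(\lambda,\lambda')$, and does not decrease when a Markov kernel is applied to both measures. On a countable product it is the infimum of the inner products of the finite marginals.

We use the following theorem of Shavgulidze \cite{Sv}; see also \cite{Kh} and \cite[\S6]{LM}.
\begin{enumerate}
\item[(F3)] For each $r\ge1$ there is a Borel probability measure on $\Diff^r(S^d)$ that is quasi-invariant under left translations by $\Diff^\infty(S^d)$.
\end{enumerate}
The associated unitary representation of $\Diff^\infty(S^d)$ is a Borel homomorphism of Polish groups, so it is continuous.

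\subsection{Compact extensions}
\begin{lemma}\label{levi}
Let $\Lambda\to L$ be a continuous proper surjective homomorphism of locally compact groups, with kernel $K$. Then the covering $\tilde L\to L$ lifts to a continuous homomorphism $\rho:\tilde L\to\Lambda$. Its image commutes with $K$, and $\Lambda=\rho(\tilde L)K$.
\end{lemma}
\begin{proof}
Suppose first that $\Lambda$ is a Lie group. Then $\operatorname{Aut}(K)^0$ is compact, so a Levi lift of $\tilde L$ centralizes $K$. The lift is unique, since $L$ has no compact factors. In general $\Lambda$ is almost connected, hence an inverse limit of Lie groups \cite{MZ}. By uniqueness, the lifts are compatible.
\end{proof}

\section{Proof of the main theorems}

\subsection{The main technical proposition}
\begin{defi}
The action $\alpha$ is \emph{bounded along $Z$} if $\alpha(\Gamma_E)$ is relatively compact in $\Diff^\infty(M)$ for every compact $E\subset L$.
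\end{defi}

\begin{prop}\label{main}
The action $\alpha$ is bounded along $Z$ in each of the following cases.
\begin{enumerate}
\item[(i)] $Z$ has property (T), and there is a $Z$-family on $M$ with vanishing exponents.
\item[(ii)] $\alpha$ preserves a volume, at almost every point at least two indices are inactive, and $J$ is the complement of a set $I$ for which $S_I$ has positive volume.
\item[(iii)] $Z=G$, and $\alpha$ has subexponential growth of derivatives.
\end{enumerate}
\end{prop}

Case (i) is proved in Section \ref{sT}, and cases (ii) and (iii) in Section \ref{sS}.

\subsection{From $Z$ to $G$}
\begin{lemma}\label{ext}
If $\alpha$ is bounded along $Z$, then $\alpha$ extends to $G$. If $Z=G$, then $\alpha$ preserves a smooth Riemannian metric.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the closure of $\{(\gamma_L,\alpha(\gamma))\}$ in $L\times\Diff^\infty(M)$. The projection $\Lambda\to L$ is proper by hypothesis, so $\Lambda$ is locally compact. The projection is onto, since $\Gamma$ is dense in $L$. Its kernel $K$ is a compact subgroup of $\Diff^\infty(M)$.

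Lemma \ref{levi} gives a continuous action $\rho$ of $\tilde L$ by diffeomorphisms, commuting with $K$. Such an action is smooth \cite{MZ}. Let $\tilde Z$ act trivially. Then $\kappa(\tilde\gamma)=\rho(\tilde\gamma)^{-1}\alpha(\gamma)$ lies in $K$, and $\kappa$ is a homomorphism. If $Z=G$, average a metric over $K$.
\end{proof}

\subsection{Finding a factor with vanishing exponents}
\begin{proof}[Proof of Theorem \ref{A}(a)]
Let $P_0\supset A$ be a minimal parabolic subgroup. By amenability, there is a $P_0$-invariant and $P_0$-ergodic probability measure $\mu$ on $X_M$ that projects to Haar measure. Its stabilizer is a parabolic subgroup $\prod Q_i$.

We use \cite[Claim 5.2 and Proposition 5.1]{BRHW1}. Almost all $A$-ergodic components of $\mu$ have the same set $\mathcal L\subset\fa^*$ of fiberwise Lyapunov functionals, and $|\mathcal L|\le d$. Moreover, every coarse root missing from the stabilizer is positively proportional to an element of $\mathcal L$.

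Let $I_0=\{i:Q_i\ne G_i\}$. For $i\in I_0$, the set $\mathcal L$ has at least $r(G_i)$ non-zero elements in $\fa_i^*$. Let $I_1$ be the set of $i\notin I_0$ such that some element of $\mathcal L$ is non-zero on $\fa_i$. The set $\mathcal L$ is invariant under $\prod_{i\in I_1}W_i$, since these $G_i$ preserve $\mu$.

A non-zero $\chi\in\fa_i^*$ has at least $r(G_i)+1$ conjugates under $W_i$. Indeed, take $\chi$ dominant and move it to its antidominant conjugate by a shortest sequence of simple reflections. The number of steps is the number of coarse roots missing from the parabolic subgroup defined by $\chi$. So if an element of $\mathcal L$ is non-zero on $\fa_i$ for all $i$ in a subset $I'\subset I_1$, its orbit has at least $\prod_{I'}(r(G_i)+1)\ge\sum_{I'}r(G_i)$ elements. For $I'\neq\emptyset$ these differ from the elements counted for $I_0$. Hence
\[
d\ge\sum_{i\in I_0\cup I_1}r(G_i).
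\]
By hypothesis some $j$ lies outside $I_0\cup I_1$. Then $\mu$ is a $G_j$-family with vanishing exponents. Apply Proposition \ref{main}(i) with $Z=G_j$, and then Lemma \ref{ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(b)]
Let $\mu$ be a $G$-ergodic component of the invariant volume on $X_M$. By cocycle superrigidity \cite{Zi,FM}, its fiberwise Lyapunov functionals are the restricted weights of a $d$-dimensional real representation of $\fg$. We claim that some $\fg_j$ acts trivially. The proof then ends as in (a).

Consider an irreducible summand on which exactly the $\fg_i$ with $i\in I\neq\emptyset$ act non-trivially. Choose $i\in I$ with $n(G_i)$ largest. As a $\fg_i$-module, the summand consists of $s$ copies of one irreducible module. The commutant of $\fg_i$ is an algebra of $s\times s$ matrices over a division algebra, and it contains the other $|I|-1$ non-compact factors. Comparing real ranks gives $s\ge|I|$. So the summand has dimension at least $|I|\,n(G_i)\ge\sum_{i'\in I}n(G_{i'})$. Summing over the summands proves the claim.
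\end{proof}

\begin{proof}[Proof of Theorems \ref{B} and \ref{C}]
On each $G$-ergodic component of the volume, the set of Lyapunov functionals is invariant under $\prod W_i$. A functional that is non-zero on $s\ge1$ of the $\fa_i$ has at least $2^s\ge2s$ conjugates. So at most $d/2$ indices are active. If $d\le2k-3$, at least two indices are inactive, and Theorem \ref{B} follows from Proposition \ref{main}(ii) and Lemma \ref{ext}. Theorem \ref{C} follows in the same way from case (iii), and from case (ii) with $I=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The action $\rho$ of Lemma \ref{ext} lies in the closure of $\alpha(\Gamma)$, so it preserves the volume. By the Borel density theorem, the Lie algebra of the stabilizer of almost every point is an ideal. It meets each $\fg_i$ non-trivially, since $d<\dim G_i$. So $\rho$ is trivial, and $\alpha(\Gamma)\subset K$.
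\end{proof}

\section{When $Z$ has property (T)}\label{sT}

Property (T) is used only in the last paragraph of this section. The lemmas will be used again in Section \ref{sS}. Fix an integer $r\ge2$.

\subsection{Frames and charts}
Let $\nu$ be a $Z$-family on $M$. The measures $\nu_\ell$, together with Haar measure on the fibers of $FM$, define an infinite $Z$-invariant measure on $X_{FM}$. Let $\cH(\nu)$ be its $L^2$-space.

\begin{lemma}\label{frames}
If $\nu$ has vanishing exponents, then $\|P\|=1$ on $\cH(\nu)$. If moreover $P$ has no spectrum in some interval $(1-\eta,1)$, then there is a $Z$-family on $FM$ whose projection is absolutely continuous with respect to $\nu$.
\end{lemma}
\begin{proof}
Let $F_R$ be the indicator function of $\{(g,u):g\in D,\ |u|\le R\}$. Its norm is at most polynomial in $R$. By \eqref{van} and Markov's inequality, for each $\varepsilon>0$ and all large $n$,
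\[
\langle P^nF_2,F_{e^{\varepsilon n}}\rangle\ge\tfrac12\|F_2\|^2 .
\]
Hence $\|P\|=1$. Under the second hypothesis there is a $Z$-invariant unit vector $F$, and $|F|^2$ is the density of the required family.
\end{proof}

Let $B$ be a closed $d$-ball with interior $B^\circ$. A \emph{chart} is a $C^r$ embedding $h:B\to M$. The charts form a Polish space $\cE$, on which $\Gamma$ acts by composition. A chart \emph{meets} $Y\subset M$ if $h(B^\circ)\cap Y\ne\emptyset$.

\begin{lemma}\label{almost}
Let $Y\subset M$ be closed and $\Gamma$-invariant, and suppose that there is a $Z$-family $\hat\nu$ on $FY$. For every $\delta>0$ there is a probability measure $\lambda$ on $X_\cE$ that projects to Haar measure, is carried by charts meeting $Y$, and satisfies $\langle P\sqrt\lambda,\sqrt\lambda\rangle\ge1-\delta$.
\end{lemma}
\begin{proof}
Restrict the measure in (F3) to a small neighborhood of a point of its support, and normalize it. Then restrict the diffeomorphisms to a small ball, which we identify with $B$. In suitable coordinates on the sphere we get a probability measure $\beta$ on $C^r$ embeddings $\psi$ of $B$ into the unit ball of $\R^d$, with $0\in\psi(B^\circ)$. A map that is $C^\infty$-close to the identity near the closed unit ball extends to a diffeomorphism of $S^d$ close to the identity. So, by continuity of the representation,
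\begin{equation}\label{cont}
\langle\sqrt{f\beta},\sqrt\beta\rangle\to1
\quad\text{as $f\to\mathrm{id}$ in $C^\infty$ on compact subsets of $\R^d$.}
\end{equation}

For a frame $u$ at $y$, let $e_{u,t}(v)=\exp_y(t'uv)$. Here $t'=\min(t,t_0(u))$, and the positive continuous function $t_0$ is chosen so that $e_{u,t}$ embeds the unit ball. Put
\[
\lambda^t_\ell=\int e_{u,t}\beta\;d\hat\nu_\ell(u).
\]
For fixed $\gamma$ and $u$, the map $e_{\gamma u,t}^{-1}\circ\gamma\circ e_{u,t}$ tends to the identity as $t\to0$, in the sense of \eqref{cont}. By concavity and the equivariance of $\hat\nu$,
\[
\Bigl\langle\sqrt{\gamma\lambda^t_\ell},\sqrt{\lambda^t_{\gamma_L\ell}}\Bigr\rangle\to1
\quad\text{for all $\gamma$ and almost all $\ell$.}
\]
Let $\lambda^t$ be the measure on $X_\cE=D\times\cE$ with fiber measures $\lambda^t_{g_L}$. If $z\in Z$ and $gz=\gamma g'$, then $g_L=\gamma_Lg'_L$. By dominated convergence, $\langle P\sqrt{\lambda^t},\sqrt{\lambda^t}\rangle\to1$.
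\end{proof}

\subsection{Regular points}
Let $S\subset M$ be a $\Gamma$-invariant Borel set of positive Lebesgue measure. Let $\Sigma$ be the support of Lebesgue measure restricted to $S$. For case (i) only $S=\Sigma=M$ is needed.

The \emph{partial chart} of $h\in\cE$ is
\[
q(h)=\operatorname{graph}(h)\cap(B^\circ\times\Sigma).
\]
The map $q$ is Borel and equivariant, with values in the space of closed subsets of $B^\circ\times M$.

\begin{defi}
A point $y\in\Sigma$ is \emph{$\Sigma$-regular} if it is the center of a closed ball $O$ with the following property. For every compact $E\subset L$ there is a compact set of $C^r$ embeddings $O\to M$ such that each $\gamma\in\Gamma_E$ agrees on $O\cap\Sigma$ with some $\varphi$ in this set, and $\varphi^{-1}(\Sigma)=O\cap\Sigma$.
\end{defi}

The set $U$ of $\Sigma$-regular points is open in $\Sigma$. It is $\Gamma$-invariant, because $\Gamma_E\gamma=\Gamma_{E\gamma_L}$. It is enough to check the definition when $E$ is one neighborhood $V$ of the identity. Indeed, $\Gamma$ is dense in $L$, so every $\Gamma_E$ is covered by finitely many left translates of $\Gamma_V$.

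\begin{lemma}\label{regular}
Let $Y\subset\Sigma$ be closed and invariant. Let $\cE_0$ be a $\sigma$-compact invariant set of charts that meet $Y$. If there is a $Z$-family $(\lambda_\ell)$ on $q(\cE_0)$, then $Y$ contains a $\Sigma$-regular point.
\end{lemma}
\begin{proof}
The set $\cE_0$ is a countable union of compact sets $\cK$, for each of which there is a closed ball $O$ centered in $Y$ with $O\subset h(B^\circ)$ for all $h\in\cK$. So we can find such a pair $(\cK,O)$, a number $c>0$, a compact set $\cK'\subset\cE_0$, and a set $E_0\subset L$ of finite positive measure, such that
\[
\lambda_\ell(q\cK)\ge2c,\qquad\lambda_\ell(q\cK')\ge1-c\qquad(\ell\in E_0).
\]
By Steinhaus' theorem, $E_0\cap v^{-1}E_0$ has positive measure for all $v$ in a neighborhood $V$ of the identity.

Let $\gamma\in\Gamma_V$. Choose $\ell\in E_0$ with $\gamma_L\ell\in E_0$ and $\gamma\lambda_\ell=\lambda_{\gamma_L\ell}$. The sets $q\cK$ and $\gamma^{-1}q\cK'$ have $\lambda_\ell$-measures adding up to more than $1$. So $q(\gamma h)=q(h')$ for some $h\in\cK$ and $h'\in\cK'$. The embedding $\varphi=h'\circ h^{-1}|_O$ has the required properties, and it lies in a compact set independent of $\gamma$.
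\end{proof}

\begin{lemma}\label{group}
Suppose that $U\ne\emptyset$.
\begin{enumerate}
\item[(a)] If $E\subset L$ and $C\subset U$ are compact, then $\Gamma_EC$ is relatively compact in $U$.
\item[(b)] The closure $\Lambda_U$ of $\Gamma$ in $L\times\operatorname{Homeo}(U)$ is locally compact, and $\Lambda_U\to L$ is proper and onto.
\item[(c)] Each element of $\Lambda_U$ is locally the restriction of a $C^r$ embedding. Its $r$-jet at $y\in U$ is well defined, and is jointly continuous in the element and in $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $C$ by the interiors of finitely many balls $O$ as in the definition, with $O\cap\Sigma\subset U$. For $y\in C$ and $\gamma\in\Gamma_E$, the image $\varphi(O)$ of a suitable ball contains a ball of fixed radius about $\gamma y$. Also $\varphi(O)\cap\Sigma=\gamma(O\cap\Sigma)\subset U$. So $\Gamma_EC$ stays at positive distance from $\Sigma\setminus U$, which proves (a).

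Part (b) follows from (a) and the Arzel\`a--Ascoli theorem, applied to $\Gamma_E$ and $\Gamma_{E^{-1}}$.

Two $C^r$ maps that agree on $\Sigma$ have the same $r$-jets at almost every point of $S$. By continuity they have the same $r$-jets at every point of $\Sigma$. This uniqueness, together with compactness of the sets of embeddings, gives (c).
\end{proof}

\subsection{From local to global}
\begin{lemma}\label{global}
Suppose that there is a $Z$-family on $M$ with vanishing exponents. Suppose also that, for every $r\ge2$, every closed invariant set carrying such a family contains an $M$-regular point. Then $\alpha$ is bounded along $Z$.
\end{lemma}
\begin{proof}
Fix $r$, and let $U$ be the set of $M$-regular points. It is non-empty. Suppose that $U\ne M$. Since $M$ is connected, there are points $y_n\in U$ converging to a point of $\partial U$.

Choose a full flag $\xi_n$ at $y_n$. Push forward a left Haar measure of $\Lambda_U$ by $(\ell,\varphi)\mapsto(\ell,D\varphi\,\xi_n)$. The result is $\Gamma$-invariant and, after normalization, projects to Haar measure on $L$. So it is a $Z$-family on the flag bundle. This bundle is compact, so a subsequence converges weakly to a $Z$-family.

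The limit is carried by flags over $\partial U$. To see this, let $E\subset L$ and $C\subset U$ be compact. By Lemma \ref{group}(a), $y_n\notin\Gamma_{E^{-1}}C$ for large $n$. Thus $\Gamma_Ey_n$ misses $C$ for large $n$.

By Lemma \ref{flag} and the hypothesis, $\partial U$ contains an $M$-regular point. This is impossible, since $U$ is open. So $U=M$ for every $r$. Hence $\Gamma_E$ and $\Gamma_{E^{-1}}$ are bounded in $C^r$ for every $r$ and every compact $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(i)]
We check the hypothesis of Lemma \ref{global}. By property (T), there is $\eta>0$ such that $P$ has no spectrum in $(1-\eta,1)$ in any unitary representation. Let $Y$ carry a family with vanishing exponents. Lemma \ref{frames} gives a $Z$-family on $FY$. Apply Lemma \ref{almost} with $\delta<\eta$. The projection of $\sqrt\lambda$ to the $Z$-invariant vectors is non-zero, and its normalized square is a $Z$-family on $\cE$. By inner regularity, $\lambda$ is carried by a $\sigma$-compact set of charts meeting $Y$. The family is carried by the union $\cE_0$ of the $\Gamma$-translates of this set. Now apply Lemma \ref{regular}.
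\end{proof}

\section{When $Z$ has at least two factors}\label{sS}

In this section $|J|\ge2$.

\subsection{A spectral gap for slow representations}
Let $(H_\ell)_{\ell\in L}$ be a measurable field of Hilbert spaces, with a unitary action of $\Gamma$ sending $H_\ell$ to $H_{\gamma_L\ell}$. Let $\cH$ be the space of sections $F(g)\in H_{g_L}$ that satisfy $F(\gamma g)=\gamma F(g)$ and are square integrable on $\Omega$. The group $Z$ acts on $\cH$ by $(zF)(g)=F(gz)$. The spaces $\cH(\nu)$ are of this form.

\begin{defi}
The representation $\cH$ is \emph{slow} if the following holds for every $F\in\cH$, $j\in J$ and $\varepsilon>0$. For all large $n$ there is a measurable field of orthogonal projections $\Pi_g$ of $H_{g_L}$, $g\in D$, of rank at most $e^{\varepsilon n}$, with
\[
\int_D\int_{G_j}\|(1-\Pi_g)F(gz)\|^2\,dm_j^{*n}(z)\,dg\le\varepsilon .
\]
\end{defi}

It suffices to check this for $F$ in a set with dense span. Taking bounded sections shows that fiberwise tensor products of slow representations are slow.

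\begin{prop}\label{gap}
In a slow representation, $P$ has no spectrum in $(1-\eta_0/4,1)$.
\end{prop}
\begin{proof}
Put $\eta=\eta_0/4$, and take distinct $i,j\in J$. Let $\cH_i$ be the spectral subspace of $P_i$ for $(1-\eta,1]$. It is invariant under $G_j$. We show that $G_j$ acts trivially on it. This suffices: the spectral subspace of $P$ for $(1-\eta,1]$ lies in every $\cH_i$, so it is then fixed by $Z$.

Suppose that $G_j$ acts non-trivially. By (F2) and the direct integral decomposition, $\cH_i$ contains a non-zero $G_j$-subrepresentation $\sigma$ with $\theta:=\|(\sigma\otimes\bar\sigma)(m_j)\|<1$. Let $F$ be a unit vector of $\sigma$. Fix $n$, and define Hilbert--Schmidt operators
\[
T_g:L^2(G_j,m_j^{*n})\to H_{g_L},\qquad T_gf=\int f(z)F(gz)\,dm_j^{*n}(z).
\]
Write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Since $T_{\gamma g}=\gamma T_g$, the operator $|T_g|=(T_g^*T_g)^{1/2}$ depends only on the class of $g$ in $\Omega$. We have $\int_\Omega\|T_g\|_2^2\,dg=1$. Let $R=\int_\Omega|T_g|\,dg$. We estimate $\|R\|_2$ from both sides, using the inequality of Araki and Yamagami \cite{AY}:
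\begin{equation}\label{ay}
\bigl\||T|-|T'|\bigr\|_2\le\sqrt2\,\|T-T'\|_2 .
\end{equation}

\emph{Lower bound.} An element $h\in G_i$ commutes with $G_j$, so
\[
\int_\Omega\|T_{gh}-T_g\|_2^2\,dg=\|hF-F\|^2 .
\]
The $m_i$-average of the right side is at most $2\eta$. By \eqref{ay}, and (F1) applied to the Hilbert space valued function $g\mapsto|T_g|$,
\[
2\eta_0\int_\Omega\bigl\||T_g|-R\bigr\|_2^2\,dg
\le\int\!\!\int_\Omega\bigl\||T_{gh}|-|T_g|\bigr\|_2^2\,dg\,dm_i(h)\le4\eta .
\]
Therefore $\|R\|_2^2\ge1-2\eta/\eta_0=1/2$.

\emph{Upper bound.} For every unit vector $w$ of $\sigma$,
\[
\int|\langle zF,w\rangle|^2\,dm_j^{*n}(z)
=\bigl\langle(\sigma\otimes\bar\sigma)(m_j)^n(F\otimes\bar F),\,w\otimes\bar w\bigr\rangle\le\theta^n .
\]
So the operator $Tf=\int f(z)\,zF\,dm_j^{*n}(z)$, with values in $\cH$, has norm at most $\theta^{n/2}$. Since $\|Rf\|\le\int_\Omega\|T_gf\|\,dg\le\|Tf\|$, the operator norm of $R$ is at most $\theta^{n/2}$.

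Let $\Pi_g$ be given by slowness. The operator $|\Pi_gT_g|$ has rank at most $e^{\varepsilon n}$, so its trace is at most $e^{\varepsilon n/2}\|T_g\|_2$. By \eqref{ay},
\[
\operatorname{tr}(|T_g|R)\le\theta^{n/2}e^{\varepsilon n/2}\|T_g\|_2+\sqrt2\,\|(1-\Pi_g)T_g\|_2\,\|R\|_2 .
\]
Integrating, and using $\|R\|_2\le1$, we get $\|R\|_2^2\le(\theta e^{\varepsilon})^{n/2}+\sqrt{2\varepsilon}$. For small $\varepsilon$ and large $n$ this contradicts the lower bound.
\end{proof}

The manifold $FM$ has a canonical volume, invariant under all diffeomorphisms of $M$. For an invariant set $S\subset M$, let $\cH_N(S)=L^2(X_{(FS)^N})$, defined using this volume. It is the $N$-th fiberwise tensor power of $\cH_1(S)$. If $\alpha$ preserves a volume, then $\cH_1(S)$ is isomorphic to $\cH(\nu)$, where $\nu$ is the normalized volume on $S$.

\begin{lemma}\label{slow}
\begin{enumerate}
\item[(a)] If $\nu$ has vanishing exponents, then $\cH(\nu)$ is slow.
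\item[(b)] If $\alpha$ has subexponential growth of derivatives, then $\cH_1(M)$ is slow, and $\|P\|=1$ on it.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Below, $C_1,C_2,\dots$ depend only on $d$. Choose $g\in D$, $y$ and $z$ at random, according to Haar measure, $\nu_{g_L}$ and $m_j^{*n}$. Put $\gamma=\gamma(g,z)$. We claim that for large $n$, with probability at least $1-\varepsilon$, the $C^2$ norm of $\gamma^{-1}$ and $|D\gamma^{-1}|$ are at most $e^{C_1\varepsilon n}$ on the ball of radius $e^{-4\varepsilon n}$ about $y$.

To see this, cut the random walk into blocks of a fixed length $n_0$. This writes $\gamma^{-1}$ as a product of elements $\gamma_s$, applied in turn along an orbit $(y_s)$ of $y$. By \eqref{van}, if $n_0$ is large, the expectation of $\sum_s\log(2|D_{y_s}\gamma_s|)$ is at most $\varepsilon^2n/2$. So this sum is at most $\varepsilon n$ with probability at least $1-\varepsilon/2$. By integrability, $\max_s|\gamma_s|=o(n)$ in probability, so the maps $\gamma_s^{\pm1}$ have $C^2$ norms $e^{o(n)}$. By induction on $s$, the successive images of the ball lie within distance $e^{-3\varepsilon n}$ of the points $y_s$. On these images $|D\gamma_s|\le2|D_{y_s}\gamma_s|$. The chain rule now gives the claim.

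Take $F(g)=1_{D_0}(g)f$ for $g\in D$, where $D_0\subset D$ and $f$ is Lipschitz with compact support in $FM$. Such sections have dense span, and $F(gz)=1_{D_0}(g')\,f\circ\gamma^{-1}$. Over each point $y$, the support of $f\circ\gamma^{-1}$ has bounded Haar measure. So the triples $(g,y,z)$ that fail the claim contribute $O(\varepsilon)$ to the mean squared norm.

Over the other points $y$, the support lies in $\{|u|\le e^{C_2\varepsilon n}\}$. By the claim, we can partition this set into at most $e^{C_3\varepsilon n}$ cells, independent of $g$ and $z$, such that $\gamma^{-1}$ maps every cell meeting the good part of the support to a set of diameter at most $e^{-\varepsilon n}$. Replace $f\circ\gamma^{-1}$ by one of its values on each such cell, and by $0$ elsewhere. These cells have bounded total measure, so the mean squared error is $O(\varepsilon)$. Let $\Pi_g$ be the projection onto the functions that are constant on cells and vanish outside them.

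(b) The block argument, with suprema over $M$, shows that $C^2$ norms also grow subexponentially. Since $|\gamma(g,z)|=O(n)$ in probability, the claim in (a) holds at all points $y$ at once, with probability tending to $1$. The same partition proves slowness. The proof of Lemma \ref{frames} gives $\|P\|=1$.
\end{proof}

\subsection{Sampling charts}
We say that $Z$ is \emph{gapped over $S$} if there is $\eta>0$ such that, for all $N\ge0$, the operator $P$ has no spectrum in $(1-\eta,1)$ on $\cH_N(S)$. By Proposition \ref{gap}, this holds whenever $\cH_1(S)$ is slow.

\begin{lemma}\label{sample}
Suppose that $Z$ is gapped over $S$. Let $Y\subset\Sigma$ be a closed invariant set that carries a $Z$-family with vanishing exponents. Then $Y$ contains a $\Sigma$-regular point.
\end{lemma}
\begin{proof}
By Lemma \ref{slow}(a), Proposition \ref{gap} and Lemma \ref{frames}, there is a $Z$-family on $FY$. Let $\lambda$ be given by Lemma \ref{almost}, with $\delta=\eta/16$.

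Let $B_1,B_2,\dots$ be closed balls in $B^\circ$ whose interiors form a base of the topology, each ball being listed infinitely often. Given a chart $h$, choose independently points $b_s$ uniformly in $B_s$, and matrices $a_s$ from a fixed absolutely continuous law on $\mathrm{GL}(d,\R)$. Record the frame $D_{b_s}h\circ a_s$ if $h(b_s)\in S$, and a symbol $*$ otherwise. This defines an equivariant Markov kernel from $\cE$ to $(FS\sqcup\{*\})^{\mathbb N}$.

The recorded sequence almost surely determines $q(h)$. Indeed, $(b,y)\in q(h)$ if and only if, along some sequence of indices, the balls $B_s$ shrink to $b$ and frames are recorded whose base points tend to $y$.

Let $\lambda_N$ be the image of $\lambda$ under the first $N$ samples. It is absolutely continuous. So $\xi_N=\sqrt{\lambda_N}$ lies in a direct sum of copies of the spaces $\cH_{N'}(S)$, $N'\le N$. By monotonicity, $\langle P\xi_N,\xi_N\rangle\ge1-\delta$. By the gap, $\xi_N$ is within distance $\sqrt{\delta/\eta}=1/4$ of a $Z$-invariant vector. Hence $\|z\xi_N-\xi_N\|\le1/2$ for all $z\in Z$ and all $N$. Let $N\to\infty$, and use that the full sequence determines the partial chart. We obtain
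\[
\bigl\|z\sqrt{q\lambda}-\sqrt{q\lambda}\bigr\|\le1/2\qquad\text{for all }z\in Z .
\]
The vector of least norm in the closed convex hull of this orbit is therefore non-zero and $Z$-invariant. Its normalized square is a $Z$-family on $q(\cE_0)$, with $\cE_0$ as in the proof of Proposition \ref{main}(i). Apply Lemma \ref{regular}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(iii)]
By Lemma \ref{slow}(b) and Proposition \ref{gap}, $Z$ is gapped over $M$, and $\cH_1(M)$ has a non-zero invariant vector. This vector gives a $Z$-family on $FM$. By Lemma \ref{flag}, its projection to $M$ has vanishing exponents. Apply Lemmas \ref{sample} and \ref{global}.
\end{proof}

\subsection{The active factors}
Assume now the hypotheses of Proposition \ref{main}(ii). The active set may vary from point to point, so we still need a gap where factors of $Z$ are active.

\begin{lemma}\label{fields}
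Let $S=S_I$ have positive volume, and let $i\in I$. There is a measurable field of non-zero linear maps $v_y:\fg_i\to T_yM$, defined for almost every $y\in S$, with
\[
D_y\gamma\circ v_y=v_{\gamma y}\circ\Ad(\gamma_i),
\]
where $\gamma_i$ is the projection of $\gamma$ to $G_i$.
\end{lemma}
\begin{proof}
In this proof $J$ is the complement of $I$, so $|J|\ge2$, and $r=2$. By Lemma \ref{slow}(a), $Z$ is gapped over $S$. The set $U$ of $\Sigma$-regular points contains almost all of $S$. Otherwise the volume on $S\setminus U$ would be a family with vanishing exponents carried by $\Sigma\setminus U$, contrary to Lemma \ref{sample}.

Lemmas \ref{group} and \ref{levi} give an action $\rho$ of $\tilde G_i$ on $U$, normalized by $\Gamma$ through $\Ad(\gamma_i)$. We show that its orbit maps are differentiable, as in the classical argument of Bochner and Montgomery. Work in coordinates near $y\in U$, and put $c(g)=\rho(g)y-y$. By Lemma \ref{group}(c), for $g,g'$ near the identity,
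\begin{equation}\label{taylor}
c(gg')=c(g)+D_y\rho(g)\,c(g')+O(|c(g')|^2).
\end{equation}
Let $g_t=\exp(tX)$, and fix a small $\tau>0$. Summing \eqref{taylor} gives
\[
c(g_{nt})=\Bigl(\sum_{s=0}^{n-1}D_y\rho(g_{st})+O(n|c(g_t)|)\Bigr)c(g_t).
\]
Let $t\to0^+$ with $nt\to\tau$. Then
\[
\frac{c(g_t)}{t}\longrightarrow\Bigl(\int_0^\tau D_y\rho(g_s)\,ds\Bigr)^{-1}c(g_\tau).
\]
So $c$ is differentiable at the identity along each one-parameter subgroup. Apply \eqref{taylor} again, in exponential coordinates of the second kind. It shows that $c$ is differentiable at the identity. Its differential $v_y$ satisfies the stated identity.

Let $S'\subset S\cap U$ be the invariant set where $v_y=0$. The group $\rho(\tilde G_i)$ fixes $S'$ pointwise, so its derivative is the identity at almost every point of $S'$. Suppose that the components of $\gamma_L$ outside $G_i$ are bounded. Then $\gamma$ is the product of an element of a fixed compact subset of $\Lambda_U$ and an element of $\rho(\tilde G_i)$. So $|D_y\gamma|$ is bounded over such $\gamma$, for almost every $y\in S'$. Thus, over $S'$, the derivative cocycle of $A_i$ is bounded along the returns to a bounded part of $D$. Its exponents vanish there. Since $i$ is active on $S$, the set $S'$ is null.
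\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(ii)]
Let $S^0$ be the set where all $j\in J$ are inactive. It has positive volume, so the volume on it is a $Z$-family with vanishing exponents. By Lemmas \ref{sample} and \ref{global}, it suffices to show that $Z$ is gapped over $M$.

Decompose $M^N$ according to the set $S_I$ in which each coordinate lies. This splits $\cH_N(M)$ into a finite direct sum. The summands with all coordinates in $S^0$ make up $\cH_N(S^0)$. This representation is slow, so Proposition \ref{gap} applies to it.

In any other summand, some coordinate is a frame $u$ at a point $y\in S_I$, where $I$ contains some $j\in J$. Take $v_y$ from Lemma \ref{fields} for this $j$. The formula
\[
(g,u)\longmapsto\bigl[u^{-1}\circ v_y\circ\Ad(g_j)\bigr]\in\mathbb P\bigl(\operatorname{Hom}(\fg_j,\R^d)\bigr)
\]
is $\Gamma$-invariant. So it defines a $G_j$-equivariant map from the corresponding part of the suspension to a compact $G_j$-space. By the Borel density theorem, $G_j$ preserves no probability measure on this projective space.

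It follows that $\|P_j\|\le1-\eta'$ on all these summands, with $\eta'>0$ independent of $N$. Otherwise there would be almost invariant unit vectors. Their squares would push forward to almost invariant probability measures on the projective space, and a weak limit would be invariant. Hence $Z$ is gapped over $M$, with $\eta=\min(\eta',\eta_0/4)$.
\end{proof}

\end{document}
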